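\documentclass{article}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{corollary}{Corollary}[section]
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}{Proposition}[section]
\newenvironment{proof}[1][Proof]{\noindent\textbf{#1.} }{\ \rule{0.5em}{0.5em}\medskip}
\newcommand{\R}{\mathbf{R}}

\begin{document}

\title{Smooth quasi-periodic galaxies and nonlinear Landau damping}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Consider the gravitational Vlasov-Poisson system in three dimensions. First, we construct nonnegative, compactly supported $C^\infty$ solutions whose gravitational field is quasi-periodic in time, with any finite list of prescribed frequencies. No Diophantine condition is needed. Such solutions exist in every $W^{s,p}$ $(p>1,\ s<\frac2p)$ neighborhood of every sufficiently regular isotropic spherical steady state of compact support. For King models and polytropes this includes every $L^p$ neighborhood, $p<\infty$. Second, the same neighborhoods contain infinite dimensional invariant tori of weak solutions, with any bounded sequence of frequencies. The proof modifies the steady state in thin layers of nearly radial orbits, following the scaling idea of Lin and Zeng for small BGK waves. This produces nested cores which can be set in motion independently.
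\end{abstract}

\section{Introduction}

Consider a galaxy, modelled as a collisionless gas of stars moving in their own gravitational field. In units with $4\pi G=1$, the equations are
\begin{subequations}\label{vp}
\begin{equation}
\partial_tf+v\cdot\nabla_xf-\nabla U\cdot\nabla_vf=0,
\end{equation}
\begin{equation}
\Delta U=\rho=\int_{\R^3}f\,dv,\qquad \nabla U\to0\ \text{ as }|x|\to\infty,
\end{equation}
\end{subequations}
where $f(t,x,v)\ge0$ and $x,v\in\R^3$. Spherical steady states that decrease with the particle energy are orbitally stable \cite{LMR}. A nearby solution may relax, by the gravitational analogue of Landau damping, or it may oscillate forever. Both behaviors are seen numerically \cite{LG,RR}, and both occur for the linearized equation \cite{Mathur,HRS,Kunze,HRSS}.

Few undamped motions are known for the nonlinear system. Kurth's ball \cite{Kurth} pulsates periodically, and it has spheroidal relatives \cite{SN}. These have a uniform density with a sharp edge and a singular distribution function. Campos, del Pino and Dolbeault \cite{CDD} constructed systems of separated clumps in rigid rotation. Quasi-periodic solutions were recently obtained for a different model, a one dimensional plasma whose distribution function is a patch \cite{FR}. To our knowledge it has been open whether (\ref{vp}) has smooth isolated solutions with several independent frequencies, and whether these can occur near the standard models.

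For a homogeneous plasma, Lin and Zeng \cite{LZ1,LZ2} showed that damping fails in $W^{s,p}$ for $s<1+\frac1p$. They add to the equilibrium a thin layer of particles, scaled so that it is small in $W^{s,p}$ but changes the dispersion relation by a prescribed amount. The modified equilibrium then carries BGK waves, which are functions of the particle energy in a moving frame. In this paper we use the same idea for galaxies. Our layers lie near the radial orbits, which have codimension two, and the moving frames are accelerated.

\begin{theorem}\label{thm-finite}
Let $1<p<\infty$ and $0\le s<\frac2p$. Assume that
\[
f_0=\mu\left(\tfrac12|v|^2+U_0(x)\right)\not\equiv0,\qquad U_0(0)=0,
\]
is a spherically symmetric steady state of (\ref{vp}) with compact support, where $0\le\mu\in C([0,\infty))\cap W^{k,p}(0,\infty)$ for an integer $k\ge s$. Fix $N\ge1$, $\omega_1,\dots,\omega_N>0$ and $\varepsilon>0$.

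Then there exist $\kappa_1,\dots,\kappa_N>0$, radial functions $U_*\in C^\infty(\R^3)$ and $V_j\in C_c^\infty(\R^3)$, and a smooth function $F$ with the following property. Whenever $\xi_j:\R\to\R^3$ satisfy
\begin{equation}\label{osc}
\ddot\xi_j=-\omega_j^2\xi_j,\qquad \sup_t\big(|\xi_j|+|\dot\xi_j|\big)\le\kappa_j,
\end{equation}
the pair
\begin{equation}\label{form}
f=F\big(x,v;\xi(t),\dot\xi(t)\big),\qquad U=U_*(x)+\sum_{j=1}^NV_j\big(x-\xi_1(t)-\dots-\xi_j(t)\big)
\end{equation}
is a $C^\infty$ solution of (\ref{vp}). The function $f(t)$ is nonnegative, it is supported in a fixed compact set, and
\begin{equation}\label{close}
\sup_{t\in\R}\|f(t)-f_0\|_{W^{s,p}(\R^6)}<\varepsilon.
\end{equation}
Moreover, $U(t,\cdot)$ determines every $\xi_j(t)$, and $f(t,\cdot)$ determines every $(\xi_j(t),\dot\xi_j(t))$.
\end{theorem}

Thus a $6N$-dimensional family of smooth galaxies evolves exactly as $N$ uncoupled harmonic oscillators. For rationally independent frequencies we get invariant $N$-tori, and in general the motion is not rigid (Corollary \ref{cor}). The theorem applies with $s=0$ to the King models and to all polytropes $\mu=(E_0-E)_+^\ell$, $0<\ell<\frac72$. For King models and for $\ell\ge1$ it applies in $H^s$ for every $s<1$.

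\begin{theorem}\label{thm-infinite}
Let $f_0,s,p,\varepsilon$ be as above and let $(\omega_j)_{j\ge1}$ be a bounded sequence of positive numbers. Then the conclusions of Theorem \ref{thm-finite} hold with $N=\infty$, except for global smoothness. The pair (\ref{form}) is a weak solution, $\nabla^2U$ is bounded, and the solution is $C^\infty$ away from the curve $x=\sum_j\xi_j(t)$.
\end{theorem}

We briefly describe the mechanism. If a radial potential equals $\frac12\omega^2|x|^2$ in a shell, the matter inside the shell acts on the outside like a uniform ball. One can then try to carry this matter along a solution of $\ddot\xi=-\omega^2\xi$. There are two obstacles. First, stars that cross the shell would see both a moving and a static potential. We remove those stars, which form a thin layer, and replace them by slower stars with the same density. A second thin layer gives $\omega$ any value we wish. Second, the moving stars disturb the density in the shell. We cancel this disturbance exactly, using nearly circular orbits.

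Several ingredients have earlier sources. Rigid oscillation in a harmonic potential is the principle behind Kohn's theorem \cite{Kohn}, and the lack of dynamical friction in uniform cores is discussed in \cite{Read}. Prescribing the potential and finding the distribution by Abel inversion goes back to \cite{Edd,BGK}. Quasi-periodic Euler flows without small divisors were built by inserting localized structures into rigidly moving regions \cite{CF,EPT}. That procedure does not apply directly here, since stars with different velocities pass through each point.

Our solutions are not spherically symmetric, and their field oscillates only in a small central region. We do not claim that they continue the linear modes of $f_0$, or that $\|f\|_{L^\infty}$ stays bounded as $\varepsilon\to0$. It would be interesting to know whether smooth invariant tori accumulate at $f_0$ when $s>\frac2p$.

The plan is as follows. In Section 2 we construct the modified steady states. In Section 3 we set their cores in motion and prove both theorems. Constants $C$ may change from line to line, and never depend on the small parameter $\delta$.

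\section{Steady states with trapped cores in $W^{s,p}$ $(s<\frac2p)$}

We write radial potentials as $U(x)=u(y)$ with $y=|x|^2$, so that $\Delta U=4yu''+6u'$. Set
\[
E=\tfrac12|v|^2+u(y),\qquad \lambda=|x\times v|^2 .
\]
Any function $\Gamma(E,\lambda)$ solves the steady Vlasov equation. Its density is $H_\Gamma(y,u(y))$, where
\begin{align}
H_\Gamma(y,u)&=\int_{\R^3}\Gamma\big(\tfrac12|v|^2+u,\ y(v_1^2+v_2^2)\big)\,dv\notag\\
&=4\pi\int_u^\infty\sqrt{2(E-u)}\ \big(K\Gamma(E,\cdot)\big)\big(2y(E-u)\big)\,dE\label{H1}\\
&=\frac\pi y\int_0^\infty\!\!\int_{\R}\Gamma\Big(\frac{w^2}2+u+\frac\lambda{2y},\ \lambda\Big)\,dw\,d\lambda .\label{H2}
\end{align}
The Abel operator $K$ and its inverse $J$ are
\[
K\psi(Y)=\frac12\int_0^1\frac{\psi(Yt)}{\sqrt{1-t}}\,dt,\qquad
Jh(Y)=\frac2\pi\int_0^1\sqrt{\frac t{1-t}}\ (h+Dh)(Yt)\,dt,
\]
with $Dh(Y)=Yh'(Y)$. The identity $KJ=I$ can be checked on monomials. Both weights have integral one. We fix a smooth nonincreasing function $\chi$ with $\{\chi=1\}=(-\infty,1]$ and $\chi=0$ on $[2,\infty)$.

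For families depending on $\delta\in(0,1)$, the notation $h=O_*(\delta^a(\delta+y)^m)$ means that
\[
|\partial_E^i\partial_y^kh|\le C_{ik}\,\delta^a(\delta+y)^{m-k}\qquad\text{for all }i,k\ge0
\]
on bounded sets. We use the same notation with $\lambda$ in place of $y$. These bounds multiply. They are preserved by a substitution $\lambda=\Lambda(y)$, and by its inverse, if $\Lambda(0)=0$, $\Lambda=O_*(\delta+y)$ and $\Lambda'\ge c>0$. To see this, rescale each dyadic interval of $\delta+y$ to unit length. The operators $K$ and $J$ preserve $O_*(\delta)$, because $t(\delta+Yt)^{-1}\le(\delta+Y)^{-1}$ for $0\le t\le1$.

We call a family of potentials $u_\delta$ \emph{tame} if each is nondecreasing, $u_\delta(0)=0$ and $u_\delta=O_*(\delta+y)$.

\begin{proposition}\label{prop}
Let $f_0,s,p,\varepsilon$ be as in Theorem \ref{thm-finite} and let $\omega_1,\dots,\omega_{N+1}>0$. There is a nonnegative, smooth, compactly supported steady state $f_*=\Gamma(E,\lambda)$, with $u(0)=0$ and $u'>0$, such that $\|f_*-f_0\|_{W^{s,p}}<\frac\varepsilon2$. There are also positive numbers $\eta_j,\delta_j$, with $8\delta_j<\eta_j$ and $8\eta_{j+1}\le\delta_j$, such that for $1\le j\le N$:

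(i) $u=\frac12\omega_j^2y$ on $[\frac{\delta_j}8,\eta_j]$, and $u=\frac12\omega_{N+1}^2y$ on $[0,\eta_{N+1}]$;

(ii) $\Gamma=0$ on the set
\[
\mathcal B_j=\{E\ge e_j,\ \lambda\le2E\delta_j\},\qquad e_j=\tfrac14\omega_j^2\eta_j;
\]

(iii) $f_*>0$ on the circular orbits with $\frac{\delta_j}2\le y\le\frac{\eta_j}2$.
\end{proposition}

\begin{proof}
We use Lemmas \ref{lem-layer}--\ref{lem-norm}, which are proved below.

\emph{Step 1: smoothing.} Let $E_0$ be the top of the support of $\mu$. Since $U_0$ is strictly increasing and $f_0$ has compact support, $U_0(R_0)>E_0$ for some $R_0$. Increase $E_0$ slightly, keeping this inequality. We may assume $k\le2$. Approximate $\mu$, uniformly and in $W^{k,p}$, by smooth functions that are positive on $[0,E_0)$ and zero beyond.

The function $g(u)=H_\mu(y,u)$ is independent of $y$ and Lipschitz. By Gronwall's inequality, the corresponding radial solutions of $\Delta U=g(U)$, $U(0)=0$, converge to $U_0$ in $C^2(B_{R_0})$. Since $dv=4\pi|v|\,dE$, the map $\varphi\mapsto\varphi(E)$ is bounded from $W^{k,p}(0,\infty)$ to $W^{k,p}$ of bounded sets, uniformly for these potentials. So the steady states converge in $W^{k,p}$. From now on we assume that $\mu$ is smooth and positive on $[0,E_0)$.

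\emph{Step 2: admissible pairs.} At first we solve the Poisson equation only on a small interval $[0,y_0]$. Put
\[
\mathcal D(\Gamma,u)=4yu''+6u'-H_\Gamma(y,u(y)).
\]
Let $\Gamma\in C^\infty([0,\infty)^2)$ and $u\in C^\infty([0,2y_0])$, with $u(0)=0$ and $u'>0$. We call $(\Gamma,u)$ \emph{admissible of depth $n$} if there are numbers
\[
E_0=e_0>\dots>e_n>0,\qquad y_0>\dots>y_n>0,\qquad \delta_1>\dots>\delta_n>0
\]
and nondegenerate compact intervals $I_j\subset(0,e_j)$ such that:

(a) $\mathcal D(\Gamma,u)=0$ on $[0,y_0]$;

(b) $\Gamma\ge0$, and its zero set is $\{E\ge E_0\}\cup\mathcal B_1\cup\dots\cup\mathcal B_n$;

(c) $2(yu)'\le\min I_j$ on $[0,2y_j]$ for $j\ge0$, and $y_j>2\delta_j$ for $j\ge1$.

\noindent By (b) and (c), $\Gamma$ is positive on
\begin{equation}\label{P}
\mathcal P_n=\{E\in I_n\}\cup\bigcup_{j<n}\{E\in I_j,\ \lambda\ge Ey_{j+1}\}.
\end{equation}
Choose any $I_0\subset(0,E_0)$ and then $y_0$ small. The original steady state is then admissible of depth $0$.

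We now give two operations on admissible pairs. Each has its own small parameter $\delta$, and changes $\Gamma$ by $O_*(\delta/(\delta+\lambda))$.

\emph{Step 3: prescribing the central frequency.} Let $(\Gamma,u)$ have depth $n$, put $\omega^2=2u'(0)$, and let $\tilde\omega>0$ be given. Set $\gamma=\tilde\omega^2-\omega^2$ and $\vartheta(Y)=\chi(Y^\tau)$ with $0<\tau<1$. Then $D^i\vartheta=O(\tau)$ for $i\ge1$. Define
\[
u_\delta(y)=u(y)+\vartheta(y/\delta)\left(\tfrac12\tilde\omega^2y-u(y)\right).
\]
This equals $\frac12\tilde\omega^2y$ for $y\le\delta$, and equals $u$ for $y\ge2^{1/\tau}\delta$. Where it differs from $u$,
\[
u_\delta'=\tfrac12\big(\omega^2+\gamma\vartheta+\gamma D\vartheta\big)(y/\delta)+O(\delta).
\]
Take $\tau$ small and then $\delta$ small. Then $u_\delta'>0$, the family is tame, and (c) persists. On the modified interval,
\begin{equation}\label{hess}
|u_\delta'|+|yu_\delta''|\le C(\omega^2+\tilde\omega^2)
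\end{equation}
with an absolute constant. Since $u=\frac12\omega^2y+O(y^2)$, we have
\[
\Delta u_\delta-\Delta u=\Phi(y/\delta)+O_*(\delta),\qquad \Phi=\gamma\big(3\vartheta+5D\vartheta+2D^2\vartheta\big).
\]
The function $\Phi$ has compact support, so $|(J\Phi)^{(i)}(Y)|\le C(1+Y)^{-3/2-i}$. Also $J\Phi$ is an average of values of $\Phi+D\Phi=3\gamma\vartheta+O(\tau)$. For small $\tau$ this gives $\inf J\Phi>-3\omega^2$.

By (a) at $y=0$, we have $3\omega^2=4\pi\int\Gamma(E,0)\sqrt{2E}\,dE$. So we can choose a smooth $\theta(E)\in[0,1]$, vanishing near $E=0$, such that
\[
\beta=4\pi\int\theta(E)\Gamma(E,0)\sqrt{2E}\,dE>0,\qquad \phi=\frac{J\Phi}\beta,\qquad \inf\phi>-1 .
\]
We add the layer
\[
G_1=\theta(E)\,\Gamma(E,\lambda)\,\phi\Big(\frac\lambda{2E\delta}\Big).
\]
Then $\Gamma+G_1$ lies between two positive multiples of $\Gamma$, uniformly in $\delta$. By Lemma \ref{lem-layer}, the density of $G_1$ is $\Phi(y/\delta)+O_*(\delta)$. Since $H_\Gamma$ is smooth and $u_\delta-u=O_*(\delta)$,
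\[
\varrho:=\mathcal D(\Gamma+G_1,u_\delta)-\mathcal D(\Gamma,u)=O_*(\delta)\quad\text{on }[0,2y_0].
\]
Lemma \ref{lem-correct} gives $G_2=O_*(\delta)$ with density $\varrho$ on $[0,y_0]$, supported in a fixed compact subset of $\mathcal P_n$. On that set $\Gamma+G_1$ has a positive lower bound. Hence $(\Gamma+G_1+G_2,u_\delta)$ is admissible of depth $n$ for small $\delta$.

\emph{Step 4: trapping.} Let $(\Gamma,u)$ have depth $n$, with $u=\frac12\omega^2y$ on $[0,\eta]$. Decrease $\eta$ so that $\omega^2\eta<e_n$, and put $e_{n+1}=\frac14\omega^2\eta$. Choose $I_{n+1}\subset(0,\frac12e_{n+1})$, and then $y_{n+1}<y_n$ so small that the first condition in (c) holds.

Let $\theta(E)=\chi(e_{n+1}/E)$. This function vanishes for $E\le\frac12e_{n+1}$, and $\{\theta=1\}=[e_{n+1},\infty)$. Choose a smooth $b\ge0$, supported in $I_{n+1}$, with
\[
\int\big(b(E)-\theta(E)\Gamma(E,0)\big)\sqrt E\,dE=0 .
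\]
With $\delta_{n+1}=\delta$, we add the layer
\[
G_1=\big(b(E)-\theta(E)\Gamma(E,\lambda)\big)\,\chi\Big(\frac\lambda{2E\delta}\Big).
\]
Then $\Gamma+G_1\ge0$, and its zero set is that of $\Gamma$ together with $\mathcal B_{n+1}$. For small $\delta$ we have $\Gamma+G_1\ge\Gamma>0$ on $\mathcal P_{n+1}$. Indeed $\theta=0$ on $I_{n+1}$, and $G_1=0$ on the rest of $\mathcal P_{n+1}$.

By Lemma \ref{lem-layer} and the choice of $b$, the density of $G_1$ is $O_*(\delta)$. Lemma \ref{lem-correct} cancels it on $[0,y_0]$ by some $G_2=O_*(\delta)$, supported in a fixed compact subset of $\mathcal P_{n+1}$. Thus $(\Gamma+G_1+G_2,u)$ is admissible of depth $n+1$ for small $\delta$.

\emph{Step 5: conclusion.} Apply Step 3 with $\tilde\omega=\omega_1$, then Step 4, then Step 3 with $\tilde\omega=\omega_2$, and so on. End with Step 3 for $\omega_{N+1}$. Let $\eta_j$ be the number $\eta$ in the $j$-th use of Step 4, and choose $\delta_j<\eta_j/8$. In the next use of Step 3, take $\delta$ so small that $u$ changes only in $[0,\delta_j/8]$, and take $\eta_{j+1}\le\delta$. This gives (i) and (ii).

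A circular orbit in (iii) has $E=\omega_j^2y<e_{j-1}$ and $\lambda/E=y$. The first relation keeps it out of $\{E\ge E_0\}$ and of $\mathcal B_i$ for $i<j$. For $i>j$ we have $y\ge\delta_j/2>2\delta_i$. For $i=j$, the inequality $y\le2\delta_j$ would give $E<e_j$. So (iii) follows from (b).

It remains to extend the solution. Near $y_0$ we have $u=U_0$. For $y\ge y_0$ we continue $u$ by solving the ordinary differential equation $4yu''+6u'=H_\Gamma(y,u)$. By (a), the continuation is smooth across $y_0$, and $u'>0$ because $H_\Gamma\ge0$.

By Lemma \ref{lem-norm}, $H_\Gamma-g$ is uniformly as small as we wish for $y_0\le y\le R_0^2$ and $u\ge0$. By Gronwall's inequality, $U-U_0$ is then as small as we wish in $C^2$ on this range. In particular $U(R_0)>E_0$, so $f_*$ has compact support.

Together with (\ref{hess}), this bounds $U$ in $W^{2,\infty}(B_{R_0})$ by a number $M$ that depends only on $f_0$ and $\max\omega_j$. Thus $M$ is known before any $\delta$ is chosen. Now $f_*-f_0$ is the sum of
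\[
\mu\big(\tfrac12|v|^2+U\big)-\mu\big(\tfrac12|v|^2+U_0\big)
\]
and the successive increments of $\Gamma$, evaluated in the final potential. The first term is small in $W^{2,p}$. Indeed, in $y\le y_0$ the function $U-U_0$ is bounded in $W^{2,\infty}$ and supported in an arbitrarily small ball. By Lemma \ref{lem-norm}, each increment is at most $C\delta^{\frac1p-\frac s2}$ in $W^{s,p}$, where $C$ depends only on $M$ and on earlier choices. Since $s<\frac2p$, we finish by taking the parameters $\delta$ successively small.
\end{proof}

\begin{lemma}\label{lem-layer}
Let $B\in C^\infty([0,\infty)^2)$ vanish unless $E$ lies in a fixed compact subset of $(0,\infty)$. Let $|\phi^{(i)}(Y)|\le C_i(1+Y)^{-3/2-i}$ for all $i$. Then
\[
G=B(E,\lambda)\,\phi\Big(\frac\lambda{2E\delta}\Big)=O_*\Big(\frac\delta{\delta+\lambda}\Big),
\]
and for any tame family $u_\delta$,
\[
H_G(y,u_\delta(y))=\Big(4\pi\int B(E,0)\sqrt{2E}\,dE\Big)(K\phi)(y/\delta)+O_*(\delta).
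\]
\end{lemma}

\begin{proof}
Direct differentiation gives $G=O_*(\delta^{3/2}(\delta+\lambda)^{-3/2})$, which implies the first claim. Also $|(K\phi)^{(i)}(Y)|\le C(1+Y)^{-1-i}$, so $K\phi(y/\delta)=O_*(\delta/(\delta+y))$.

Fix $y'>0$, independent of $\delta$, such that $2(yu_\delta)'\le E$ for $y\le y'$ and $E$ in the support of $B$. For $y\ge y'$ we use (\ref{H2}). There the $y$-derivatives fall only on $1/y$ and on the first argument of $G$, and $\int|\partial_E^iG|\,d\lambda\le C\delta$ on bounded intervals. So both terms in the claimed identity are $O(\delta)$, with all derivatives.

For $y\le y'$ we use (\ref{H1}). Write $B=B(E,0)+\lambda B_1$. Since $\lambda B_1\phi(\lambda/2E\delta)=O_*(\delta)$, this part has density $O_*(\delta)$. The other part has density
\[
4\pi\int B(E,0)\sqrt{2E}\,\sqrt{1-q}\ (K\phi)\Big((1-q)\frac y\delta\Big)\,dE,\qquad q=\frac{u_\delta(y)}E\le\frac12 .
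\]
Replacing $q$ by $0$ changes the integrand by $q\,O_*(\delta/(\delta+y))$. This is $O_*(\delta)$, because $q=O_*(\delta+y)$.
\end{proof}

\begin{lemma}\label{lem-correct}
Fix $y_0>\dots>y_n>0$ and nondegenerate compact intervals $I_0,\dots,I_n\subset(0,\infty)$. Let $u_\delta$ be tame, with $2(yu_\delta)'\le\min I_j$ on $[0,2y_j]$. If $\varrho=O_*(\delta)$ on $[0,2y_0]$, then there is $G=O_*(\delta)$ such that
\[
H_G(y,u_\delta(y))=\varrho(y)\quad\text{for }0\le y\le y_0 .
\]
The support of $G$ lies in a compact subset, independent of $\delta$, of the set $\mathcal P_n$ in (\ref{P}).
\end{lemma}

\begin{proof}
Set $y_{n+1}=0$. We treat $j=n,n-1,\dots,0$ in turn. At stage $j<n$ we assume that $\varrho$ vanishes on $[0,y_{j+1}]$.

For $E\in I_j$ and $y\le2y_j$, put $\Lambda_E(y)=2y(E-u_\delta(y))$. The hypothesis gives $\Lambda_E'\ge E$ and $E-u_\delta\ge\frac E2$. Define $h_E$ by
\[
h_E(\Lambda_E(y))=\frac{\chi(y/y_j)\,\varrho(y)}{4\pi\sqrt{2(E-u_\delta(y))}},
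\]
and extend it by zero to larger arguments. Take $a_j\in C_c^\infty(I_j)$ with $\int a_j=1$, and set
\[
G^{(j)}=a_j(E)\,(Jh_E)(\lambda)\,\chi\Big(\frac\lambda{2Ey_j}\Big)=O_*(\delta).
\]
This function vanishes for $\lambda<Ey_{j+1}$, since $Ey_{j+1}\le\Lambda_E(y_{j+1})$.

For $y\le y_j$, formula (\ref{H1}) involves only $\lambda\le2Ey_j$. By $KJ=I$, the density of $G^{(j)}$ equals $\varrho$ there. For $y\ge y_j$, formula (\ref{H2}) shows that this density is $O(\delta)$ with all derivatives. So the remaining density is $O_*(\delta)$ and vanishes on $[0,y_j]$, and we pass to the next stage. Finally take $G=\sum_jG^{(j)}$.
\end{proof}

\begin{lemma}\label{lem-norm}
Let $G=O_*(\delta/(\delta+\lambda))$ vanish for $E\ge E_0$. Let $U\ge0$ be radial and nondecreasing, with $U(R_0)>E_0$ and $\|U\|_{W^{2,\infty}(B_{R_0})}\le M$. Then
\[
\|G(E,\lambda)\|_{W^{s,p}(\R^6)}\le C\delta^{\frac1p-\frac s2},
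\]
where $C$ depends on $U$ only through $M$. Moreover, $|H_G(y,u)|\le C\delta(1+|\log\delta|)$ for $y_0\le y\le R_0^2$ and $u\ge0$.
\end{lemma}

\begin{proof}
On bounded sets of phase space, $|\nabla\lambda|\le C\sqrt\lambda$ and $|\nabla^2\lambda|\le C$. Hence
\[
|\nabla^iG(E,\lambda)|\le C\delta(\delta+\lambda)^{-1-i/2},\qquad i=0,1,2.
\]
The part of a bounded set where $\lambda\le l$ has measure at most $C\int_{B_{R_0}}l\,|x|^{-2}dx=Cl$. Since $p>1$, the $L^p$ norm is at most $C\delta^{1/p}$ and the $W^{2,p}$ norm is at most $C\delta^{1/p-1}$. Interpolation gives the first bound. The second follows from (\ref{H2}).
\end{proof}

\section{Invariant tori in $W^{s,p}$ $(s<\frac2p)$}

We begin with an inversion lemma for the harmonic potential. Unlike Lemma \ref{lem-correct}, it controls the support on both sides.

\begin{lemma}\label{lem-circ}
Let $\omega>0$ and $\varrho\in C_c^\infty((0,\infty))$. Let $\mathcal N\subset\R^6$ be a neighborhood of the circular orbits
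\[
\{x\cdot v=0,\ |v|=\omega|x|,\ |x|^2\in\operatorname{supp}\varrho\}.
\]
Then there is $P\in C_c^\infty(\mathcal N)$ with $\int P\,dv=\varrho(|x|^2)$. It is rotation invariant, even in $v$, and constant along solutions of $\ddot x=-\omega^2x$.
\end{lemma}

\begin{proof}
By rescaling $v$ we may take $\omega=1$. Put
\[
E=\tfrac12(|x|^2+|v|^2),\qquad b=(b_1,b_2)=\big(\tfrac12(|x|^2-|v|^2),\ x\cdot v\big).
\]
The flow preserves $E$ and rotates $b$. The circular orbits are given by $b=0$, and $y=E+b_1$.

We look for $P=G(E,b)$, with $G$ radial in $b$, supported near $\operatorname{supp}\varrho\times\{0\}$. For fixed $x$, the map $v\mapsto b$ sends $dv$ to $2\pi y^{-1/2}db$ on the region $\{2yb_1+b_2^2\le y^2\}$. This region contains the relevant values of $b$ when the support is thin. So we need
\begin{equation}\label{radon}
\int_{\R^2}G(y-b_1,b)\,db=m(y):=\frac{\sqrt y\,\varrho(y)}{2\pi}.
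\end{equation}

Let $\Box=\partial_E^2-\Delta_b$, with the fundamental solution
\[
\mathcal E=\frac1{2\pi}(E^2-|b|^2)^{-1/2}\,\mathbf 1_{\{E>|b|\}}.
\]
Let $\sigma(E,b)$ be a smooth cut-off, radial in $b$, equal to $1$ near the origin and supported in a small ball. With $*$ denoting convolution in $E$, define
\[
G=-\big([\Box,\sigma]\mathcal E\big)*m=m\otimes\delta_{b=0}-\Box\big((\sigma\mathcal E)*m\big).
\]
This distribution has the required support. It is smooth near $b=0$, since the commutator vanishes near the origin and $\mathcal E$ is smooth near the rest of that axis. It is smooth for $b\ne0$, since there
\[
(\sigma\mathcal E)*m=\frac1{2\pi}\int_0^\infty\sigma(|b|\cosh t,b)\,m(E-|b|\cosh t)\,dt .
\]
Finally, $\Box[\varphi(E+b_1)]=0$ for every smooth $\varphi$. Therefore
\[
\iint G\,\varphi(E+b_1)\,dE\,db=\int m\varphi ,
\]
which is (\ref{radon}).
\end{proof}

Let $(f_*,U)$ be the steady state of Proposition \ref{prop}. Define the inner potentials
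\[
W_j(x)=\big(U(x)-\tfrac12\omega_j^2|x|^2\big)\mathbf 1_{\{|x|^2\le\delta_j/8\}},\qquad W_{N+1}=0 .
\]
They are smooth by (i). We write $z=(x,v)$.

\begin{lemma}\label{lem-move}
Fix $j\le N$. For small $\zeta=(\xi,\dot\xi)\in\R^6$ there is $f_j(z;\zeta)\ge0$, smooth in $(z,\zeta)$, with $f_j(z;0)=f_*(z)$ and the following properties.

(i) If $\ddot\xi=-\omega_j^2\xi$ and $\zeta(t)$ stays small, then $f_j(z;\zeta(t))$ solves (\ref{vp}) with the potential
\[
U^\xi=U(x)-W_j(x)+W_j(x-\xi).
\]

(ii) For $|x|^2\ge\frac34\eta_j$ we have $f_j=f_*$ and $U^\xi=U$.

(iii) For $|x-\xi|^2<\frac15\delta_j$ we have $f_j=f_*(z-\zeta)$ and $\nabla U^\xi=\nabla U(x-\xi)-\ddot\xi$.
\end{lemma}

\begin{proof}
We drop the index $j$ from $\omega,\eta,\delta,W$. Split
\[
f^{\rm in}=\chi\Big(\frac\lambda{E\delta}\Big)f_*,\qquad f^{\rm out}=f_*-f^{\rm in}.
\]
Since $\lambda\le2yE$, the cut-off equals $1$ for $y\le\frac\delta2$. So both parts are smooth, and $f^{\rm out}$ vanishes for $y\le\frac\delta2$. Both parts are nonnegative and constant along the orbits of $U$. Where $f^{\rm in}\ne0$, Proposition \ref{prop}(ii) gives $u(y)\le E<\frac14\omega^2\eta$, hence $y<\frac\eta2$.

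Let $\rho^{\rm in}$ be the density of $f^{\rm in}$, and put $\bar\rho=\rho^{\rm in}-\Delta W$. Then $\bar\rho=3\omega^2$ for $y\le\frac\delta2$, and $\bar\rho=0$ for $y\ge\frac\eta2$. Thus
\[
\nabla\bar\rho=x\,\varrho(|x|^2),\qquad \operatorname{supp}\varrho\subset[\tfrac\delta2,\tfrac\eta2].
\]
By Proposition \ref{prop}(iii), we can apply Lemma \ref{lem-circ} to $\varrho$ with
\[
\mathcal N=\{f_*>0\}\cap\{\tfrac\delta3<y<\tfrac{2\eta}3\}.
\]
With the resulting $P$, and with $(x_\tau,v_\tau)=z-\tau\zeta$, define
\[
c(z;\zeta)=\int_0^1\big(\xi\cdot x_\tau+\omega^{-2}\dot\xi\cdot v_\tau\big)\,P(x_\tau,v_\tau)\,d\tau ,
\]
\[
f_j(z;\zeta)=f^{\rm out}(z)+f^{\rm in}(z-\zeta)+c(z;\zeta).
\]

For small $\zeta$, the function $c$ is supported in a fixed compact subset of $\mathcal N$. On that set $f_j$ is uniformly close to $f_*$, hence positive. Elsewhere $f_j$ is a sum of two nonnegative terms. Properties (ii) and (iii) follow from the supports and from the identity
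\begin{equation}\label{force}
\nabla U^\xi=\omega^2x+\nabla W(x-\xi)=\nabla U(x-\xi)-\ddot\xi ,
\end{equation}
which holds when $|x|^2,|x-\xi|^2\le\eta$.

We check the Vlasov equation term by term. On the support of $f^{\rm out}$ we have $U^\xi=U$. On the support of $f^{\rm in}(z-\zeta)$, identity (\ref{force}) says that $x-\xi(t)$ moves in the potential $U$. On the support of the integrand of $c$, the force is $-\omega^2x$. There $x_\tau$ and $\xi$ both solve the harmonic oscillator equation, so both factors of the integrand are conserved.

For the Poisson equation, we use that $P$ is even in $v$:
\[
\int c\,dv=\int_0^1\xi\cdot\nabla\bar\rho(x-\tau\xi)\,d\tau=\bar\rho(x)-\bar\rho(x-\xi).
\]
Therefore
\begin{align*}
\int(f_j-f_*)\,dv&=(\rho^{\rm in}-\bar\rho)(x-\xi)-(\rho^{\rm in}-\bar\rho)(x)\\
&=\Delta W(x-\xi)-\Delta W(x)=\Delta(U^\xi-U).
\end{align*}
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-finite}]
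We may assume $\omega_j\ne\omega_{j+1}$ for all $j$. Otherwise we insert an extra frequency between equal ones, take its $\xi$ to be zero, and at the end add together the $V_j$ with a common center. Choose $\omega_{N+1}\ne\omega_N$, and let $(f_*,U)$ be given by Proposition \ref{prop}.

Put $\zeta_j=(\xi_j,\dot\xi_j)$, $X_j=\xi_1+\dots+\xi_j$ and $Z_j=(X_j,\dot X_j)$, with $X_0=0$. For $0\le n\le N$ define
\begin{align}
f^{(n)}&=f_*(z)+\sum_{j=1}^n\big(f_j(\,\cdot\,;\zeta_j)-f_*\big)(z-Z_{j-1}),\label{sum}\\
U^{(n)}&=U(x)+\sum_{j=1}^n\big(W_j(x-X_j)-W_j(x-X_{j-1})\big).\notag
\end{align}
We claim that this is a nonnegative solution of (\ref{vp}). We also claim that in the ball $\{|x-X_n|^2<\frac15\delta_n\}$, which is all of $\R^3$ for $n=0$,
\begin{equation}\label{frame}
f^{(n)}=f_*(z-Z_n),\qquad \nabla U^{(n)}=\nabla U(x-X_n)-\ddot X_n .
\end{equation}

The Vlasov and Poisson equations are local in $x$. They are invariant under passage to an accelerated frame,
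\[
(f,U)\mapsto\big(f(t,x-X,v-\dot X),\ U(t,x-X)-\ddot X\cdot x\big).
\]
Suppose the claim holds for $n$. By Lemma \ref{lem-move}(ii), the next terms are supported in $\{|x-X_n|^2\le\frac34\eta_{n+1}\}$, a compact subset of the ball in (\ref{frame}). In that ball, $(f^{(n+1)},U^{(n+1)})$ is the solution of Lemma \ref{lem-move} seen in the frame $X_n$. So it is a nonnegative solution everywhere. Lemma \ref{lem-move}(iii) then gives (\ref{frame}) for $n+1$.

We take $F=f^{(N)}$. Its potential has the form (\ref{form}), with
\[
U_*=U-W_1,\qquad V_j=W_j-W_{j+1}.
\]
For $\kappa_j$ small enough, the $j$-th term in (\ref{sum}) has $W^{s,p}$ norm at most $2^{-j-1}\varepsilon$. This proves (\ref{close}).

It remains to recover the parameters. For $y\le\eta_{j+1}$ we have $V_j=\frac12(\omega_{j+1}^2-\omega_j^2)y$. So the support of $V_j$ has outer radius $r_j\ge\sqrt{\eta_{j+1}}$. The terms $V_i(x-X_i)$ with $i>j$ are supported in $\{|x-X_j|^2\le\frac34\eta_{j+1}\}$. Hence the convex hull of the support of $\sum_{i\ge j}V_i(x-X_i)$ is the ball of radius $r_j$ about $X_j$. Thus the potential determines $X_1,X_2,\dots$ in turn.

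Finally, consider the shell $\frac18\delta_j<|x-X_j|^2<\frac15\delta_j$. By (\ref{frame}), the density there is $3\omega_j^2$ and the mean velocity is $\dot X_j$. So $f$ determines $\dot X_j$ as well.
\end{proof}

\begin{corollary}\label{cor}
Let $f$ be a solution given by Theorem \ref{thm-finite}.

(i) Suppose the $\omega_j$ are rationally independent and no $\xi_j$ vanishes identically. Then the closure of the orbit of $f$ is an $N$-torus, on which (\ref{vp}) acts as the linear flow with frequencies $(\omega_1,\dots,\omega_N)$.

(ii) If some $\xi_j\not\equiv0$, then $\nabla U(t)$ has no limit in $L^2$ as $t\to\pm\infty$.

(iii) If $|\xi_1(t)|$ is not constant, then $\rho(t)$ is not a rigid motion of a fixed density.
\end{corollary}

\begin{proof}
The map $(\zeta_1,\dots,\zeta_N)\mapsto F$ is continuous and injective on a compact set. It conjugates the oscillator flow to the flow of (\ref{vp}), which gives (i).

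In (ii), $\nabla U(t)$ is a nonconstant quasi-periodic function with values in $L^2$, so it has no limit.

For (iii), note that the exterior field is radial, so the center of mass is the origin at all times. An isometry taking $\rho(0)$ to $\rho(t)$ is therefore orthogonal. It preserves $U_*$, so it takes the support of $U(0)-U_*$ to that of $U(t)-U_*$. Hence it takes $\xi_1(0)$ to $\xi_1(t)$, and $|\xi_1|$ is constant.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm-infinite}]
We may again assume $\omega_j\neq\omega_{j+1}$. We alternate Steps 3 and 4 of Proposition \ref{prop} indefinitely. The bound $M$ in Step 5 depends only on $f_0$ and $\sup\omega_j$. So we can choose the parameters $\delta$ to make both bounds of Lemma \ref{lem-norm} summable, with arbitrarily small sums.

Every increment of $\Gamma$ made after $\mathcal B_n$ was created vanishes on $\mathcal B_n$. On the rest of $\{E\ge e_n\}$ we have $\lambda\ge2e_n\delta_n$, so there the increment is $O(\delta)$ in every $C^k$ on bounded sets. Since $e_n\to0$, we can also arrange that $\Gamma$ converges in $C^\infty_{\rm loc}(\{E>0\})$. The increments are $O(\delta)$ on each compact set of circular orbits in (iii) that has already been fixed. We make their sum there less than half of the minimum of $\Gamma$ at the time the set was fixed.

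On $[0,y_0]$ the potentials stabilize away from $y=0$, and they are bounded in $W^{2,\infty}$. We continue the limit beyond $y_0$ as in Step 5. This gives a steady state $f_*\in W^{s,p}$ within $\frac\varepsilon2$ of $f_0$. It is smooth for $x\ne0$, $\nabla^2U$ is bounded, and the first part of (i), together with (ii) and (iii), holds for every $j$.

The proof of Lemma \ref{lem-move} applies to this state, with the equations understood weakly near $x=\xi$. Indeed, $\bar\rho$, $P$ and $c$ involve only the region where $f_*$ is smooth. Translations are continuous in $W^{s,p}$, so we can choose $\kappa_j$ as before. Then each $(f^{(n)},U^{(n)})$ in (\ref{sum}) is a nonnegative weak solution.

As $n\to\infty$, $f^{(n)}$ converges in $W^{s,p}$, uniformly in $t$. By (\ref{frame}), the $U^{(n)}$ have uniformly bounded Hessians. They stabilize outside balls that shrink to $X_\infty(t)=\sum_j\xi_j(t)$, so $\nabla U^{(n)}$ converges uniformly. The limit is therefore a weak solution satisfying (\ref{form}) and (\ref{close}). Near any point off the curve $x=X_\infty(t)$ the sums are finite and smooth. The parameters are recovered as in the proof of Theorem \ref{thm-finite}.
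\end{proof}

\begin{thebibliography}{99}
\bibitem{BGK} I. B. Bernstein, J. M. Greene, M. D. Kruskal, Exact nonlinear plasma oscillations, Phys. Rev. 108 (1957), 546--550.
\bibitem{CDD} J. Campos, M. del Pino, J. Dolbeault, Relative equilibria in continuous stellar dynamics, Comm. Math. Phys. 300 (2010), 765--788.
\bibitem{CF} N. Crouseilles, E. Faou, Quasi-periodic solutions of the 2D Euler equation, Asymptot. Anal. 81 (2013), 31--34.
\bibitem{Edd} A. S. Eddington, The distribution of stars in globular clusters, Mon. Not. R. Astron. Soc. 76 (1916), 572--585.
\bibitem{EPT} A. Enciso, D. Peralta-Salas, F. Torres de Lizaur, Quasi-periodic solutions to the incompressible Euler equations in dimensions two and higher, J. Differential Equations 354 (2023), 170--182.
\bibitem{FR} L. Franzoi, E. Roulley, Quasi-periodic traveling electron layers, arXiv:2605.25885.
\bibitem{HRSS} M. Had\v zi\'c, G. Rein, M. Schrecker, C. Straub, Damping versus oscillations for a gravitational Vlasov-Poisson system, Arch. Ration. Mech. Anal. 249 (2025).
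\bibitem{HRS} M. Had\v zi\'c, G. Rein, C. Straub, On the existence of linearly oscillating galaxies, Arch. Ration. Mech. Anal. 243 (2022), 611--696.
\bibitem{Kohn} W. Kohn, Cyclotron resonance and de Haas-van Alphen oscillations of an interacting electron gas, Phys. Rev. 123 (1961), 1242--1244.
\bibitem{Kunze} M. Kunze, A Birman-Schwinger Principle in Galactic Dynamics, Birkh\"auser, 2021.
\bibitem{Kurth} R. Kurth, A global particular solution to the initial-value problem of stellar dynamics, Quart. Appl. Math. 36 (1978), 325--329.
\bibitem{LMR} M. Lemou, F. M\'ehats, P. Rapha\"el, Orbital stability of spherical galactic models, Invent. Math. 187 (2012), 145--194.
\bibitem{LZ1} Z. Lin, C. Zeng, Small BGK waves and nonlinear Landau damping, Comm. Math. Phys. 306 (2011), 291--331.
\bibitem{LZ2} Z. Lin, C. Zeng, Small BGK waves and nonlinear Landau damping (higher dimensions), Indiana Univ. Math. J. 61 (2012), 1711--1735.
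\bibitem{LG} P. D. Louis, O. E. Gerhard, Can galaxies oscillate? A self-consistent model of a non-stationary stellar system, Mon. Not. R. Astron. Soc. 233 (1988), 337--365.
\bibitem{Mathur} S. D. Mathur, Existence of oscillation modes in collisionless gravitating systems, Mon. Not. R. Astron. Soc. 243 (1990), 529--536.
\bibitem{RR} T. Ramming, G. Rein, Oscillating solutions of the Vlasov-Poisson system: a numerical investigation, Phys. D 365 (2018), 72--79.
\bibitem{Read} J. I. Read, T. Goerdt, B. Moore, A. P. Pontzen, J. Stadel, G. Lake, Dynamical friction in constant density cores: a failure of the Chandrasekhar formula, Mon. Not. R. Astron. Soc. 373 (2006), 1451--1460.
\bibitem{SN} S. Sridhar, R. Nityananda, Undamped oscillations of collisionless stellar systems: spheres, spheroids and discs, J. Astrophys. Astron. 10 (1989), 279--293.
\end{thebibliography}

\end{document}
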